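# A Polynomial-time Approximation Scheme for Planar Linear Arrangement

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the minimum linear arrangement problem, the vertices of a graph with edge costs must be placed at the points $1,\dots,n$ so that the cost-weighted sum of edge lengths is as small as possible. We give a randomized polynomial-time approximation scheme for planar graphs. The best ratio previously known for them was $O(\log\log n)$, obtained by Rao and Richa in 1998.

The degree of the polynomial does not depend on the accuracy, and the scheme applies to every class of graphs that excludes a fixed minor.

## 1 Introduction

Not everyone can sit next to all of their friends. *Minimum linear arrangement* asks for the best compromise: given a graph $G=(V,E)$ with edge costs $c$, find a bijection $\pi:V\to\{1,\dots,n\}$ minimizing $\sum_{uv\in E}c(uv)\,|\pi(u)-\pi(v)|$. It is one of the classical NP-hard layout problems [GJS76].

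**Background.** Recursive balanced partitioning gives an $O(\log^2 n)$-approximation [LR99]. Even, Naor, Rao, and Schieber [ENRS00] introduced spreading metrics and obtained $O(\log n\log\log n)$, which Rao and Richa [RR04] improved to $O(\log n)$. Semidefinite programming gives $O(\sqrt{\log n}\log\log n)$ [CHKR10, FL07]. A recent preprint of Bonnet [Bon26] shows that every constant ratio is NP-hard to achieve, even on cubic graphs.

Can one do better on planar graphs? Rao and Richa gave an $O(\log\log n)$-approximation for them, and that ratio is still the one in use (see, e.g., [KTK+26]). The usual route to a planar approximation scheme is a reduction to bounded treewidth. Here that does not suffice: we know of no earlier approximation scheme even for series-parallel graphs.

**Our results.** We show that the planar problem can be approximated arbitrarily well.

**Theorem 1.1.** *Minimum linear arrangement has a randomized polynomial-time approximation scheme on planar graphs.*

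The proof makes no use of an embedding, and it gives a stronger statement.

**Theorem 1.2.** *Fix $h$ and $\varepsilon>0$. On a $K_h$-minor-free graph with nonnegative edge costs, a randomized algorithm finds an arrangement of expected cost at most $(1+\varepsilon)\mathrm{OPT}$ in expected time $f(h,\varepsilon)\,n^{O_h(1)}$.*

No arrangement costs less than $\mathrm{OPT}$, so Markov's inequality and repetition turn this into a high-probability guarantee.

### 1.1 Related work

Unweighted trees can be arranged optimally in polynomial time [Shi79]. Approximation schemes are known for dense graphs [AFK02] and for graphs of bounded vertex cover number [FHRS13]. Series-parallel graphs of maximum degree $\Delta$ have a $14\Delta^2$-approximation [ESS14].

Our starting point is the bicriteria scheme of Fox, Klein, and Mozes [FKM15] for planar bisection. They greedily extract a *skeleton* of nested regions with low cost-to-weight ratio and charge its cost to the weight enclosed. They then use the absence of further low-ratio regions to control what remains. We apply this idea with a different ratio, the one used in region growing [LR99].

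Minor-free metrics embed with expected distortion $1+\varepsilon$ into graphs of polylogarithmic treewidth [CLPP23], and Le [Le26] has reached the optimal bound $O(\log n)$ for fixed $\varepsilon$. Our dynamic program needs much smaller width, so we do not use these embeddings. Like Le, we use a radius function defined by the volumes of balls.

We borrow several other ideas. The passage from lengths to capacities is due to Räcke [Räc08] and Andersen and Feige [AF09]. Lemma 4.4 is a covering argument in the style of Gehring's lemma [Geh73]. The convex hulls of Section 8 are relatives of Sidney's decomposition [Sid75] and of typical sequences [BK96].

## 2 Overview

### 2.1 Framework for the approximation scheme

A short reduction in Section 3 shows that the following theorem is enough.

**Theorem 2.1.** *In the setting and time bound of Theorem 1.2, one can find an arrangement of expected cost at most $(1+\varepsilon)\mathrm{OPT}+C\cdot c(E)$, where $C$ depends only on $h$ and $\varepsilon$.*

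The outline resembles Klein's framework [Kle08]. For each of polynomially many assignments $\ell$ of lengths to edges, the algorithm performs four steps. It returns the best result.

1. *Skeleton step:* Repeatedly contract a set of low ratio. Each contraction produces a subproblem, called a *piece*.
2. *Host step:* Partition each piece into *boxes*, and reroute the edges between boxes through new vertices called *hubs*. The resulting *host* has a tree structure in which every subtree is attached to only $\log^{o(1)}n$ hubs.
3. *Dynamic-programming step:* Arrange each host almost optimally, ignoring the cost of edges passing over vertices of their own box.
4. *Lifting step:* Order the inside of each box crudely, and substitute the arrangements of the pieces into one another.

### 2.2 Host construction overview

The *volume* of an edge is its cost times its length. Think of the volume of a ball divided by its radius as its *thickness*. A long strip has the same thickness at many scales, whereas a square grid gets thinner as one zooms in. Matters become hard when thickness falls and then rises again. Once no low-ratio set remains, this happens on only a negligible fraction of the volume.

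A piece therefore has two kinds of territory. Where thickness has stayed near its top-level value, balls have small nets, and the net points serve as hubs. Where thickness has dropped, it stays low. There the excluded minor gives cheap cuts into boxes whose internal order hardly matters.

Two difficulties remain. First, a long strip is cut at about $\log n$ scales, and we cannot afford the same rerouting error at each of them. We use a much finer net for such edges, and observe that a random cut comes near few of its points. Second, rerouting is cheap with respect to $\ell$, but it must be cheap with respect to the unknown optimal arrangement. This is why many assignments $\ell$ are tried.

The dynamic program needs each subtree of the host to occupy few intervals. Plot the cut inside a subtree against the weight placed so far. We show that it suffices to interrupt the subtree at a few vertices of the lower convex hull of this plot.

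## 3 Preliminaries

We write $\partial U$ for the set of edges leaving $U$, $\deg(v)$ for the total cost of the edges at $v$, and $\deg(U)=\sum_{v\in U}\deg(v)$. We assume that $h\ge5$ and that $\varepsilon$ is small.

**Removing the additive term.**

**Lemma 3.1.** *Theorem 2.1 implies Theorem 1.2.*

*Proof.* Let $\nu$ be a large odd integer. Form $G'$ by attaching $\nu-1$ leaves to each vertex $v$, by edges of cost $\deg(v)/(\varepsilon\nu)$. Then $G'$ excludes $K_h$ and has total cost at most $3c(E)/\varepsilon$. The *cloud* of $v$ consists of $v$ and its leaves. We measure arrangements of $G'$ by giving each vertex width $1/\nu$.

Fix an arrangement of $G'$, and independently pick a uniform member $v^\circ$ of each cloud. Let $\frac12\pm x_v$, with $x_v\ge0$, be the widths of $v$'s cloud on the two sides of the midpoint of $v$. Let $f_v$ be the expected width of other clouds between $v$ and $v^\circ$. Summing two arithmetic series shows that the leaf edges of $v$ cost
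$$\varepsilon^{-1}\deg(v)(\beta+x_v^2+f_v),\qquad \beta=(1-\nu^{-2})/4.$$
Put $C_0=2\beta c(E)/\varepsilon\le\mathrm{OPT}(G)/\varepsilon$. Placing the clouds one after another gives $\mathrm{OPT}(G')\le\mathrm{OPT}(G)+C_0$.

Arrange $G$ in the order of the vertices $v^\circ$. Consider an edge $uv$ with $u$ left of $v$ in $G'$, and let $\tau$ be the width of all other clouds between $u$ and $v$. Its expected new length is at most $1+\tau+f_u+f_v$. Let $\alpha$ be the probability that $u^\circ$ is right of $v$, and $\alpha'$ the probability that $v^\circ$ is left of $u$. The length of $uv$ in $G'$ is at least $1+\tau-x_u-x_v-\alpha-\alpha'$.

If $u^\circ$ is right of $v$ and $v^\circ$ is right of $u$, then either $v^\circ$ lies between $u$ and $u^\circ$, or $u^\circ$ lies between $v$ and $v^\circ$. Since $\alpha'\le\frac12+x_v$, we get $f_u+f_v\ge\alpha(1-\alpha')\ge\alpha/2-x_v$. A symmetric bound holds for $\alpha'$. So the expected length of $uv$ grows by at most $3(x_u+x_v)+5(f_u+f_v)$.

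As $3x\le x^2/\varepsilon+9\varepsilon/4$ and $5\le1/\varepsilon$, the expected cost for $G$ is at most the cost for $G'$, minus $C_0$, plus $5\varepsilon c(E)$. Apply Theorem 2.1 to $G'$ with accuracy $\varepsilon^2$, and take $\nu\ge C/\varepsilon^2$. The result has expected cost $(1+O(\varepsilon))\mathrm{OPT}(G)$. ∎

**Basic definitions.** We may assume that $G$ is connected. Rounding costs up to multiples of $\varepsilon c_{\max}/n^3$ and rescaling, we may also assume that they are positive integers of size $n^{O(1)}$.

Constants in $O(\cdot)$ may depend on $h$. The notation $o(\cdot)$ refers to $n\to\infty$ with $h$ and $\varepsilon$ fixed, and is uniform over inputs. Below a threshold $n_0(h,\varepsilon)$ we try all arrangements. We write $\mathrm{polylog}$ for $\log^{O(1)}n$. Running times are in expectation.

Let $\Lambda$ be the least power of two that is at least $\log\log n$, and set
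$$\delta=\varepsilon^3,\qquad I=\lceil\sqrt\Lambda\,\rceil,\qquad K=100^{4I},\qquad t=2K^2\Lambda^3 .$$
Thus $K$ grows faster than every power of $\Lambda$, while $t=\log^{o(1)}n$.

Our graphs have integer vertex weights $w\ge0$. A vertex is *loaded* if its weight is positive. In an arrangement, the position of $v$ is $w(v)/2$ plus the weight preceding $v$, and edge lengths are differences of positions. Every vertex of $G$ gets weight $n$. From now on $\mathrm{OPT}$ refers to these weights, so it is $n$ times the original optimum. For a vertex set or graph $U$, let $\omega(U)=\sum_{v\in U}w(v)\deg(v)$.

We often use the following *covering fact*. From a finite family of balls, greedy selection by decreasing radius gives disjoint balls whose doubles contain all the centers.

**Spreading lengths.** For edge lengths $\ell$, let $\mathrm{vol}(\ell)=\sum_ec(e)\ell(e)$. The lengths are *spreading* if every set with at least two loaded vertices has weight at most its diameter. The diameter of a vertex set is measured in the ambient graph unless we say otherwise.

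The linear program of [ENRS00] minimizes $\sum_{uv\in E}c(uv)d(u,v)$ over metrics with $\sum_{v\in U}d(u,v)\ge(|U|^2-1)/4$ whenever $u\in U$. It is a relaxation of the original problem and is solvable in polynomial time. Hence $\ell_0=\lceil4nd\rceil$ is spreading on $G$, and $\mathrm{vol}(\ell_0)\le5\,\mathrm{OPT}$.

**Decompositions.** The next three constructions take polynomial time.

**Lemma 3.2** ([KPR93]; see also [CF25])**.** *For any $\Delta>0$, a $K_h$-minor-free graph with edge lengths has a random partition into sets of diameter at most $\Delta$ that splits each ball of radius $s$ with probability $O(s/\Delta)$.*

**Lemma 3.3** ([CKR04])**.** *Suppose each point of a finite metric space is within $\Delta/4$ of one of at most $t$ centers. There is a random partition into at most $t$ sets of diameter at most $\Delta$ that splits each set of diameter $s$ with probability $O(s\log t/\Delta)$.*

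**Lemma 3.4** ([DHK05])**.** *For any $k$, the edges of a $K_h$-minor-free graph can be partitioned into $k+1$ sets so that deleting any one set leaves treewidth $O(k)$.*

We also need the rounding of Rao and Richa [RR04]. We repeat their argument because our vertices have weights.

**Lemma 3.5.** *Given a $K_h$-minor-free graph $F$ with total weight $n^{O(1)}$ and spreading lengths $\ell$, one can find an arrangement of cost $O(\Lambda)\mathrm{vol}(\ell)+\omega(F)/2$ in polynomial time.*

*Proof.* The term $\omega(F)/2$ pays for endpoints, so we count only the weight strictly between the ends of each edge. We recurse on connected induced subgraphs, whose lengths remain spreading. Let the current one have weight $W$ and volume $M$. If it has at most one loaded vertex, put that vertex first.

Otherwise we choose a set $U$ and a constant $b\ge8$. If some vertex weighs at least $W/8$, let $U$ consist of it. If not, apply Lemma 3.2 with $\Delta=W/8$. Every cluster weighs at most $W/8$. After resampling, half the weight lies on vertices whose balls of radius $W/b$ are not split. Let $U$ consist of those vertices in a group of clusters chosen so that $W/8\le w(U)\le W/4$.

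In both cases, cutting at a distance $s\in(0,W/b)$ from $U$ leaves on each side either weight at most $7W/8$ or a single loaded vertex. The recursion therefore has depth $O(\log n)$.

If some such cut costs at most $M/(W\log n)$, make it and put one side before the other. These steps cost $O(\mathrm{vol}(\ell))$ in total. Otherwise, half the values $s$ give cuts of cost between $M/(W\log n)$ and $2bM/W$. So for some $y$, the values giving cost in $[y,2y)$ have measure $\Omega(W/\Lambda)$. Cut at all of them and list the resulting layers in order. Each vertex lies under cut edges of cost at most $4y$. The cut edges have volume $\Omega(yW/\Lambda)$ and are never seen again. ∎

## 4 Skeleton construction

Fix spreading integer lengths $\ell$ on $G$ of size $n^{O(1)}$. The algorithm maintains a partition of $V$ into connected *parts*, and the multigraph obtained by contracting them. A part $x$ has weight $n|x|$. An edge between parts $x$ and $y$ gets length $\mathrm{diam}(x\cup y)$, measured in $(G,\ell)$. These lengths satisfy the triangle inequality.

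Let $S$ be a set of at least two parts that induces a connected subgraph. Write $D(S)$ for the diameter of that subgraph in its own metric, and $\mathrm{vol}(S)$ for its volume. We say that $S$ has *low ratio* if
$$c(\partial S)\le\delta\cdot\mathrm{vol}(S)/D(S).$$
The set of all parts has low ratio, since it has no boundary.

The *piece* $\Gamma(S)$ is built from the subgraph induced by $S$. For each edge of $\partial S$, attach to its end in $S$ a pendant edge of the same cost and of length $D(S)$. Then subdivide every edge into unit-length edges of the same cost. New vertices have weight zero. The piece is $K_h$-minor-free and has diameter at most $3D(S)$. Its volume $\mathrm{vol}(\Gamma)$ is the total cost of its unit edges.

> **Algorithm 1: Skeleton$(G,\ell)$**
>
> Start with singleton parts. While more than one part remains:
> 1. Let $S$ be the set of all parts.
> 2. While the parts in some ball of $\Gamma(S)$ form a low-ratio proper subset $S'$ of $S$, set $S\leftarrow S'$.
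> 3. Output $\Gamma(S)$, and merge $S$ into one part.

Every edge of $G$ becomes internal in exactly one merge. The next lemma shows that the skeleton pays for itself.

**Lemma 4.1.** *Summed over the output pieces $\Gamma$ and their parts $x$,*
$$\sum\mathrm{vol}(\Gamma)\le(1+3\delta)\mathrm{vol}(\ell),\qquad\sum\deg(x)\,\mathrm{diam}(x)\le2\delta\,\mathrm{vol}(\ell),$$
$$\sum\omega(\Gamma)\le2n\,c(E)+2\delta\,\mathrm{vol}(\ell).$$

*Proof.* The part $x$ formed from $S$ satisfies $w(x)\le\mathrm{diam}(x)\le D(S)$ and $\deg(x)=c(\partial S)$. The merge removes volume $\mathrm{vol}(S)$. It lengthens each edge of $\partial S$ by at most $D(S)$, which adds volume at most $\delta\,\mathrm{vol}(S)$. Hence $\sum\mathrm{vol}(S)\le\mathrm{vol}(\ell)/(1-\delta)$. The pendant edges of $\Gamma(S)$ have volume at most $\delta\,\mathrm{vol}(S)$, and the same quantity bounds $\deg(x)\mathrm{diam}(x)$. Singleton parts contribute $2n\,c(E)$ to the last sum. ∎

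In particular the pieces have polynomial size. For a fixed output piece $\Gamma=\Gamma(S)$, we write
$$D=D(S),\qquad\theta=\mathrm{vol}(\Gamma)/D,\qquad\mu(x,r)=\deg(B(x,r)),$$
where $B(x,r)$ is the closed ball in $\Gamma$.

**Lemma 4.2.** *Unit lengths are spreading on $\Gamma$, and $w(\Gamma)\le D$. If a connected set $P$ has weight greater than its diameter, then it contains exactly one loaded vertex $x$, and $c(\partial P)=\deg(x)$.*

*Proof.* Distinct parts $x,y$ are at distance at least $\mathrm{diam}(x\cup y)$, so the first sentence follows from the spreading of $\ell$. Thus $P$ has one loaded vertex $x$. Every subdivided edge at $x$ has length at least $w(x)$, so $P$ consists of $x$ and a proper initial segment of each of these edges. ∎

The following lemma records that no low-ratio set remains.

**Lemma 4.3.** *For every vertex $x$ of $\Gamma$ and every integer $1\le s<D/2$, we have $\mu(x,s)\le(9s/\delta)\,c(\partial B(x,s))$.*

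*Proof.* Let $B=B(x,s)$, and let $S'$ be the set of parts in $B$. If $S'$ is empty, then $B$ is a path of at most $2s$ edges within one subdivided edge, and the claim is clear.

Otherwise each edge of $\partial S'$, pendant or not, has at most $2s$ unit edges inside $B$ and at least one in $\partial B$. If $|S'|\ge2$, then $S'$ is connected and $D(S')\le2s<D$. So $S'$ is a proper subset of $S$ and does not have low ratio. This gives $\mathrm{vol}(S')\le(2s/\delta)c(\partial B)$. The edges inside $B$ therefore cost at most $(4s/\delta)c(\partial B)$. Finally, $\mu(x,s)$ counts these edges twice and $\partial B$ once. ∎

Call a vertex $x$ *exceptional* if either

- $\mu(x,s)>K\theta s$ for some $1\le s\le3D$, or
- $\mu(x,s)>\theta s/\sqrt K$ and $\mu(x,r)<\theta r/K$ for some $1\le s\le r\le3D$.

Let $Z$ be the set of exceptional vertices.

**Lemma 4.4.** *We have $\deg(Z)\le2^{-\Omega(\delta\sqrt\Lambda)}\mathrm{vol}(\Gamma)$. In particular, $\Lambda^{O(1)}\deg(Z)=o(\mathrm{vol}(\Gamma))$.*

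*Proof.* Fix $\lambda>0$. An *$i$-witness* for $x$ is a pair $(s,r)$, with $s$ a positive integer and $s\le r\le3D$, such that
$$\mu(x,s)>100^i\lambda s\quad\text{and}\quad\mu(x,r)<100^{-i}\lambda r .$$
These inequalities force $s<100^{-2i}r$. Let $Z_i$ be the set of vertices with an $i$-witness, so that $Z_0\supseteq Z_1\supseteq\cdots$. Comparing balls gives the following.

(∗) If $(s,r)$ is an $(i+1)$-witness for $y$, then $(5s,r/2)$ is an $i$-witness for every vertex within $4s$ of $y$.

Take $x\in Z_{i+1}$ and choose its $(i+1)$-witness with $s$ largest. Put $\tau=100^{i+1}\lambda$. By maximality $\mu(x,5s)\le5\tau s$, and by (∗) we have $B(x,2s)\subseteq Z_i$.

Each $y\in B(x,2s)\cap Z_{i+2}$ has an $(i+2)$-witness $(s_y,r_y)$. Here $s_y<s$, since otherwise (∗) would contradict the choice of $s$. Apply the covering fact to the balls $B(y,s_y)$. The selected balls are disjoint, lie in $B(x,5s)$, and have degree more than $100\tau s_y$. So their radii sum to at most $s/20$. The double of $B(y,s_y)$ meets at most $5s_y$ spheres around $x$. Hence at least $s/2$ of the spheres of radii $s+1,\dots,2s$ avoid $Z_{i+2}$.

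The sphere of such a radius $p$ has degree at least $c(\partial B(x,p))$, which is at least $\delta\tau/18$ by Lemma 4.3. Therefore
$$\deg\bigl(B(x,2s)\cap(Z_i\setminus Z_{i+2})\bigr)\ge\delta\tau s/36\ge\delta\,\mu(x,5s)/180 .$$
Now apply the covering fact to the balls $B(x,2s)$ for $x\in Z_{i+1}$. We obtain $\deg(Z_{i+1})\le(180/\delta)\deg(Z_i\setminus Z_{i+2})$, and so $\deg(Z_{i+2})\le\deg(Z_i)/(1+\delta/180)$.

Since $\mu(x,3D)=2\theta D$, exceptional vertices of the first kind lie in $Z_I$ for $\lambda=\theta K^{1/4}$. Those of the second kind lie in $Z_I$ for $\lambda=\theta K^{-3/4}$. ∎

## 5 Regions and hubs

We continue with a fixed piece. A vertex $y$ is *$s$-regular* if $\theta r/K\le\mu(y,r)\le K\theta r$ for every real $r\in[s,3D]$. The upper bound then holds for all $r\ge s$. Let $\rho(x)$ be the least positive integer $s$ such that some $s$-regular vertex is within distance $s$ of $x$. Then $\rho\le3D$, and $\rho$ changes by at most one along an edge.

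**Lemma 5.1.** *Let $s\ge1$, and let $U$ be a set of vertices with $\rho\le s$ and pairwise distances greater than $4s$. Then $|U|\le\max\{1,2KD/s\}$. If $U$ has diameter at most $r$, where $r\ge s$, then $|U|\le4K^2r/s$.*

*Proof.* If $s>3D$ then $|U|\le1$. Otherwise pick an $s$-regular vertex within $s$ of each member of $U$. The balls of radius $s$ around these vertices are disjoint, and each has degree at least $\theta s/K$. Their total degree is at most $2\theta D$. They also lie within $4r$ of any one of their centers, so their total degree is at most $4K\theta r$. ∎

Let $\sigma_0$ be $2^i$ times the least power of two that is at least $3D$, where $i$ is uniform in $\{0,\dots,\log\Lambda-1\}$. Let $J$ be the least integer with $\Lambda^{J-3}\ge\log^2n$. Thus $J=O(\Lambda)$ and $\Lambda^J=\mathrm{polylog}$. Define
$$\sigma_j=\sigma_0\Lambda^{-j},\qquad r_j=\Lambda^3\sigma_j,\qquad\sigma_j^*=r_{j+J}\le\sigma_j/\log^2n .$$
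The *last level* is the first $j$ with $\sigma_j<2$. There are $O(\log n)$ levels.

We build a tree of vertex sets called *regions*, starting with all of $\Gamma$ at level $0$. A region $X$ at level $j$ has diameter at most $r(X):=r_j$. If $j\ge1$, its vertices have $\rho<2\sigma_{j-1}$.

> **Algorithm 2: Divide$(X,j)$**
>
> At the last level, set $Y(X)=X$ and perform only Step 3.
> 1. Choose an integer $s\in[\sigma_j,2\sigma_j)$ minimizing the cost of the edges between $X'=\{x\in X:\rho(x)\le s\}$ and $Y(X)=X\setminus X'$.
> 2. Let $N(X)$ be a maximal subset of $X'$ with pairwise distances greater than $8\sigma_j$. Partition $X'$ by Lemma 3.3, with centers $N(X)$ and $\Delta=r_{j+1}$. The resulting sets are the children of $X$. Divide each of them at level $j+1$.
> 3. Partition $Y(X)$ into boxes, as described in Section 6.

By Lemma 5.1, $|N(X)|\le t$. Let $N^*(X)$ be a maximal subset of $\{x\in X':\rho(x)\le\sigma_j^*\}$ with pairwise distances greater than $4\sigma_j^*$. The same lemma gives $|N^*(X)|\le4K^2r_j/\sigma_j^*$.

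A *hub* of $X$ is a new vertex of weight zero that is *located* at a vertex of $X$. Distances to hubs are distances to their locations. Every region has a *central* hub $z(X)$, located arbitrarily.

An edge is *severed at $X$* if one of the three steps separates its ends. Each severed edge is assigned a hub of $X$ and a *toll*. Edges assigned to the same net point share one hub.

- An edge severed in Step 2 is *deep* if it has an end with $\rho\le\sigma_j^*$. Its hub is at the point of $N^*(X)$ nearest that end. Its toll is $\sigma_j^*$.
- Any other edge severed in Step 1 or 2 has its hub at the point of $N(X)$ nearest an end in $X'$. Its toll is $\sigma_j$.
- An edge severed in Step 3 has hub $z(X)$ and toll $r_j$.

In every case both ends are within a constant times the toll of the hub.

Since $\log t=O(\sqrt\Lambda)$, Step 2 splits a given subset of $X'$ of diameter $s$ with probability
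$$O(\Lambda^{-3/2}s/\sigma_j).\tag{1}$$
A point of $N^*(X)$ is used only if the part of $X'$ within $5\sigma_j^*$ of it is split. So the expected number used is $O(K^2\Lambda^{3/2})=o(t)$. The edges between children have expected cost $o(\deg(X)/\sigma_j)$.

We redraw the partition until at most $t$ points of $N^*(X)$ are used and the edges between children cost at most $\deg(X)/\sigma_j$. Each draw succeeds with probability at least $1/2$, so (1) remains valid. Every region has at most $2t+1$ hubs.

**Lemma 5.2.** *Every region satisfies $\deg(X)\le2K\theta\,r(X)$. The edges severed at $X$ in Steps 1 and 2 cost $\theta\cdot\mathrm{polylog}$.*

*Proof.* An $r_j$-regular vertex lies within $r_j$ of $X$, and its ball of radius $2r_j$ contains $X$. In Step 1 an edge is cut by at most one value of $s$. So each of the two steps severs cost at most $\deg(X)/\sigma_j\le2K\Lambda^3\theta$. ∎

**Lemma 5.3.** *Over all edges severed in Steps 1 and 2, the sum of cost times toll has expectation $o(\mathrm{vol}(\Gamma))$.*

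*Proof.* By the choice of $s$, the contribution of Step 1 is at most the cost of the edges whose smaller $\rho$-value lies in $\bigcup_j[\sigma_j,2\sigma_j)$. Over the choice of $\sigma_0$, a given edge has this property with probability at most $1/\log\Lambda$.

For Step 2, fix an edge and use (1). A level at which it would be deep contributes $O(1/\log^2n)$ to its expected toll. At any other level where it can be severed, its ends satisfy $\sigma_j^*<\rho<2\sigma_j$. There are at most $J$ such levels, and each contributes $O(\Lambda^{-3/2})$. Both totals are $o(1)$. ∎

**Lemma 5.4.** *The expectation of $\sum_Xr(X)$ is at most $D\cdot\mathrm{polylog}$.*

*Proof.* The root contributes $O(\Lambda^4D)$. Fix $\sigma_0$ and a level $j\ge1$. Take a maximal set of vertices with $\rho\le2\sigma_{j-1}$ and pairwise distances greater than $8\sigma_{j-1}$. By Lemma 5.1 it has at most $\mathrm{polylog}\cdot D/r_j$ members. Every region of level $j$ meets the ball of radius $8\sigma_{j-1}$ around one of them.

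Fix such a ball. A region of level $i<j$ has at most $t$ children meeting it. By (1), it has more than one with probability at most $\Lambda^{i-j+1}$. So the expected number of regions of level $j$ meeting the ball is at most
$$\prod_{g\ge0}(1+t\Lambda^{-g})\le t^{O(\log t)}=2^{O(\Lambda)}=\mathrm{polylog}.$$
Sum over the balls and the levels. ∎

## 6 Boxes

This section contains the only use of the excluded minor.

**Lemma 6.1.** *Let $X$ have level $j$, and write $Y=Y(X)$ and $\sigma=\sigma_j$. In polynomial time one can partition $Y$ into $O(\Lambda^5)$ boxes $P$, and find an* inner arrangement *of each $\Gamma[P]$, with the following properties.*

1. *The edges between boxes cost*
$$O\!\left(\frac{\deg(Y)}{\Lambda^4\sigma}+\frac{\deg(Y\cap Z)}{\sigma}+\frac{\Lambda^6\theta\,w(Y)}{\sqrt K\,\sigma}\right).$$
*There are no such edges if $w(Y)>r_j$.*
2. *Each box $P$ either has $w(P)\le2\sigma$, or has a single loaded vertex $x$ and $c(\partial P)=\deg(x)$.*
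3. *The inner arrangements have total cost*
$$O\bigl(\deg(Y)/\Lambda+\Lambda\deg(Y\cap Z)+\Lambda^7\theta\,w(Y)/\sqrt K\bigr)+\omega(Y)/2.$$

*Proof.* If $w(Y)=0$, use one box. If $w(Y)>r_j$, then $Y$ has a single loaded vertex. Let its component in $\Gamma[Y]$ be one box, arranged with that vertex first, and let the rest be another. Lemma 4.2 gives Property 2. These cases cover the last level, where $r_j<n$. So assume $0<w(Y)\le r_j$ and $\sigma\ge2$.

A vertex $x\in Y$ has $\rho(x)>\sigma$, so it is not $\sigma$-regular. If $x\notin Z$, it is the lower bound in the definition of regularity that fails. Hence
$$\mu(x,s)\le\theta s/\sqrt K\qquad\text{for all }x\in Y\setminus Z\text{ and }1\le s\le\sigma.\tag{2}$$

*The partition.* Apply Lemma 3.2 to the components of $\Gamma[Y]$ with $\Delta=\sigma/2$, and split the resulting sets into connected *clusters*. After resampling, the edges between clusters cost $O(\deg(Y)/\sigma)$, and those among them with an end in $Z$ cost $O(\deg(Y\cap Z)/\sigma)$.

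Contract the clusters. By Lemma 3.4, deleting a set $F$ of edges of cost $O(\deg(Y)/(\Lambda^4\sigma))$ leaves treewidth $O(\Lambda^4)$. A tree decomposition of width $O(\Lambda^4)$ can be found in time $2^{O(\Lambda^4)}n^{O(1)}$ [RS95], which is polynomial. Repeatedly take a lowest node whose subtree carries remaining weight more than $\sigma/\Lambda^2$, select the clusters in its bag, and discard the subtree. This selects $O(\Lambda^6w(Y)/\sigma)$ clusters, whose removal leaves components of weight at most $\sigma/\Lambda^2$.

If a selected cluster lies in $Z$, add its boundary in $\Gamma[Y]$ to $F$. Otherwise take a vertex $x\notin Z$ in it. By (2), some integer $s\in[\sigma/2,\sigma)$ has $c(\partial B(x,s))\le2\theta/\sqrt K$. This ball contains the cluster, and we add its boundary to $F$. The cost of $F$ obeys the bound in Property 1.

Call a component of $\Gamma[Y]-F$ *heavy* if it weighs more than $\sigma/\Lambda^2$. Each heavy component is a box. Pack the other components into *light* boxes of weight at most $2\sigma/\Lambda^2$, all but one of weight at least $\sigma/\Lambda^2$. There are at most $\Lambda^5+1$ boxes. A heavy component meets a selected cluster, so it lies inside a cluster contained in $Z$ or inside one of the chosen balls. Its diameter is at most $2\sigma$, and Lemma 4.2 gives Property 2.

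*The inner arrangements.* By (2), the heavy boxes have total degree at most $\deg(Y\cap Z)+O(\Lambda^6\theta\,w(Y)/\sqrt K)$. We arrange them by Lemma 3.5 with unit lengths.

For a light box $P$ we first shrink the lengths. Let $Q$ be the set of $x\in P$ such that $w(P\cap B(x,s))>8s/\Lambda^2$ for some $s\ge1$. Any such $s$ is less than $\sigma/4$. The covering fact and (2) give
$$\deg(Q\setminus Z)\le\Lambda^2\theta\,w(P)/\sqrt K.$$
Give length $16$ to the edges of $\Gamma[P]$ with an end in $Q$, and length $16/\Lambda^2$ to the others.

These lengths are spreading. Indeed, let $U\subseteq P$ consist of at least two loaded vertices. Let $u,v\in U$ realize its diameter $\Delta\ge w(U)$ in $\Gamma$. Any $u$–$v$ path in $\Gamma[P]$ has at least $\Delta$ edges, which is enough if $w(U)\le16\Delta/\Lambda^2$. Otherwise each of its first $\Delta$ vertices $x$ has $U\subseteq B(x,2\Delta)$ and so lies in $Q$. The path then has length at least $16\Delta$.

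Lemma 3.5 with these lengths gives Property 3. ∎

## 7 The host

The host $H$ of $\Gamma$ consists of the vertices of $\Gamma$ and all hubs. Edges inside boxes are kept. An edge $e$ severed at level $j$, with hub $z_e$, is replaced by two paths, one for each end $u$:
$$z_e,\ z(X_{j+J}),\ z(X_{j+J+1}),\ \dots,\ z(X_{j'}),\ u.$$
Here $X_i$ is the region of level $i$ containing $u$, and $j'$ is the last level at which there is one. If $j'<j+J$, the path is the single edge $z_eu$. All these edges have cost $c(e)$. Their total length is at most a constant times the toll of $e$, because $\sum_{i\ge j+J}r_i\le2\sigma_j^*$.

Let $\mathrm{Hubs}(X)$ consist of the hubs of $X$ and of its $J$ nearest ancestors. It has at most $k:=(J+1)(2t+1)=\log^{o(1)}n$ members. Every edge of $H$ not inside a box joins, for some $X$, a vertex of $Y(X)$ or a hub of $X$ to a member of $\mathrm{Hubs}(X)$.

**Lemma 7.1.** *In polynomial time one can build a host with the following properties.*

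1. *Its volume, with lengths measured in $\Gamma$, is at most $(1+o(1))\mathrm{vol}(\Gamma)$.*
2. *The cost of all inner arrangements plus $\sum_Pw(P)c(\partial P)$ is at most $2\omega(\Gamma)+o(\mathrm{vol}(\Gamma))$.*
3. *$\sum_Xr(X)\le D\cdot\mathrm{polylog}$.*
4. *The hubs of any one region have total degree at most $\theta\cdot\mathrm{polylog}$.*

*Proof.* The sets $Y(X)$ partition $\Gamma$, and $\theta\,w(\Gamma)\le\mathrm{vol}(\Gamma)$. So by Lemmas 4.4 and 6.1, the sum of cost times toll over Step 3 is $o(\mathrm{vol}(\Gamma))$. Repeat the construction until the quantities in Lemmas 5.3 and 5.4 are at most four times the bounds on their expectations. Properties 1 and 3 follow.

By Lemmas 4.4 and 6.1, the inner arrangements cost $\omega(\Gamma)/2+o(\mathrm{vol}(\Gamma))$. Consider a box $P$ of level $j$ with $0<w(P)\le2\sigma_j$. Every edge of $\partial P$ was severed at a level at most $j$ and has toll at least $\sigma_j$. For a deep edge this holds because its end in $P$ has $\rho>\sigma_j$. Such boxes therefore contribute $o(\mathrm{vol}(\Gamma))$ to Property 2. The other boxes contribute at most $\omega(\Gamma)$.

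By Lemmas 5.2 and 6.1, the edges severed at one region cost $\theta\cdot\mathrm{polylog}$. The hubs of $X$ serve only edges severed at $X$ or its ancestors, which gives Property 4. ∎

### 7.1 Choosing the lengths

Let $G_\ell$ be $G$ with each edge $e$ subdivided into $\ell(e)$ unit edges. Define a map $\varphi$ from $\Gamma$ to $G_\ell$ as follows. Send each part to one of its vertices, send each subdivided edge along a shortest path, and collapse each pendant edge. This map does not increase distances. Extend it to hubs through their locations.

For a parameter $a_0\le\theta$, the piece has the following *demands* in $G_\ell$.

- **(D1)** For each edge $xy$ of $H$, an amount $c(xy)$ between $\varphi(x)$ and $\varphi(y)$.
- **(D2)** For each part $x$, a total amount $\deg(x)$ from $\varphi(x)$, spread evenly over the vertices of $x$.
- **(D3)** For each region $X$, an amount $a_0$ from $\varphi(z(X))$ to the image of each member of $\mathrm{Hubs}(X)$. If $w(Y(X))>0$, there is also a total amount $a_0$ from $\varphi(z(X))$, spread evenly over the vertices of $G$ that belong to parts in $Y(X)$.

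**Lemma 7.2.** *For a suitable $a_0=\theta/\mathrm{polylog}$, the sum of amount times distance over the demands of all pieces is at most $(1+6\delta)\mathrm{vol}(\ell)$.*

*Proof.* By Lemmas 4.1 and 7.1, (D1) and (D2) contribute at most $(1+5\delta+o(1))\mathrm{vol}(\ell)$.

The (D3) demands of $X$ contribute at most $a_0$ times $r(X)\cdot\mathrm{polylog}+\max_x\mathrm{diam}(x)$, where $x$ ranges over the parts in $Y(X)$. Write $r=r(X)$, and suppose $\mathrm{diam}(x)>2r$. Every subdivided edge at $x$ is then longer than $2r$, and an $r$-regular vertex lies within $r$ of $x$. Hence $\theta r/K\le\mu(x,2r)\le5r\deg(x)$. Since $\sum_x\deg(x)\mathrm{diam}(x)\le2\,\mathrm{vol}(\Gamma)$, the diameters of such parts sum to at most $10KD$.

So (D3) contributes $a_0D\cdot\mathrm{polylog}$, which is $o(\mathrm{vol}(\Gamma))$ for suitable $a_0$. ∎

Let $p$ give the positions in an optimal arrangement of $G$, extended linearly along the edges to $G_\ell$. Let $\Phi(\Gamma)$ be the sum, over the demands of $\Gamma$, of the amount times the absolute difference of $p$ at the two ends.

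**Lemma 7.3.** *In polynomial time one can find a list of length functions $\ell$, together with their pieces and hosts, such that each has $\mathrm{vol}(\ell)=O(\mathrm{OPT}/\varepsilon)$ and at least one has $\sum_\Gamma\Phi(\Gamma)\le(1+O(\varepsilon))\mathrm{OPT}$.*

*Proof.* Given a nonzero vector $y\ge0$ on $E$, scale it so that $\mathrm{vol}(y)=\mathrm{vol}(\ell_0)/\varepsilon$. The lengths $\ell=\ell_0+\lceil y\rceil$ are spreading, and $\mathrm{vol}(\ell)\le(1+2\varepsilon)\mathrm{vol}(y)$. Build the hosts for $\ell$, and route all demands on shortest paths. Let $\mathrm{load}(e)$ be the average flow on the unit edges of $e$. By Lemma 7.2,
$$\sum_ey(e)\,\mathrm{load}(e)\le\sum_e\ell(e)\,\mathrm{load}(e)\le(1+O(\varepsilon))\sum_ey(e)c(e).$$
Moreover $\mathrm{load}(e)/c(e)\le n^{O(1)}$.

This is an oracle for the multiplicative-weights method for packing constraints [AHK12]. After polynomially many calls, the average load of every edge $e$ is at most $(1+O(\varepsilon))c(e)$. In each call, $\sum_\Gamma\Phi(\Gamma)\le\sum_{uv\in E}\mathrm{load}(uv)\,|p(u)-p(v)|$. Average over the calls. ∎

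## 8 Schedules

Fix a piece $\Gamma$ and its host $H$, and abbreviate $\Phi=\Phi(\Gamma)$ and $\omega=\omega(\Gamma)$.

Make each box a child of its region. Then join each region to its children by a balanced binary tree. The result is a binary tree $\mathcal T$ of depth $O(\sqrt\Lambda\log n)$ whose leaves are the boxes. For a node $A$, we define three sets:

- $\mathrm{In}(A)$ consists of the box vertices and hubs belonging to its subtree.
- $E(A)$ consists of the edges with an end in $\mathrm{In}(A)$.
- $\mathrm{Bag}(A)$ consists of the ends of those edges outside $\mathrm{In}(A)$. These are at most $k$ hubs of proper ancestors of $A$.

A *schedule* is an ordered partition of the vertices of $H$ into *blocks*. Each block is a single hub or a subset of one box, possibly empty. A *break* is a position just before or after a block, and its *cut* is the cost of the edges crossing it.

The *gross cost* of a schedule is the sum, over blocks, of the weight times the average of the two adjacent cuts. For singleton blocks this is the cost of the arrangement. The *net cost* is defined in the same way, except that blocks of a box $P$ are not charged for edges of $E(P)$.

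A *run* of $A$ is a maximal sequence of consecutive blocks belonging to $\mathrm{In}(A)$. Let $q=\log^{0.7}n$. A schedule is *simple* if every node has at most $q$ runs and every box has at most $q$ blocks. We show in two steps that a good simple schedule exists. Both steps belong to the analysis only.

In an arrangement, let $\mathrm{span}(A)$ be the weight of the shortest interval containing $\mathrm{In}(A)$.

**Lemma 8.1.** *For some $a=\theta/\mathrm{polylog}$, there is an arrangement of $H$ whose cost plus $a\sum_A\mathrm{span}(A)$ is at most $(1+o(1))(\Phi+\omega)+o(\mathrm{vol}(\Gamma))$.*

*Proof.* We assign real coordinates. An unloaded vertex $x$ gets $p'(x)=p(\varphi(x))$. Each part $x$ independently gets a uniform point $p'(x)$ in the union of the intervals $[p(u)-n/2,\,p(u)+n/2]$ for $u\in x$. The expected weight in any fixed interval is then at most its length. By (D1) and (D2),
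$$\sum_{xy\in E(H)}c(xy)\,\mathbf E|p'(x)-p'(y)|\le\Phi+\omega/2 .$$

For a region $X$, let $R(X)\ge1$ be the least power of two such that the interval of that radius around $p'(z(X))$ has two properties. It contains the coordinates of $\mathrm{Hubs}(X)$, and the expected weight of $Y(X)$ outside it is at most $w(Y(X))/\log^2n$. Markov's inequality, (D3), and Lemma 7.1(3) give
$$\sum_XR(X)\le(\Phi/a_0+D)\cdot\mathrm{polylog}.\tag{3}$$
The term $D$ also covers the offsets of at most $n/2$, because at most $D/n$ regions have $w(Y(X))>0$.

Independently for each $X$, choose $R'(X)$ uniformly in $[R(X),2R(X)]$. *Clamp* $Y(X)$ by moving each of its vertices to the nearest point of the interval of radius $R'(X)$ around $p'(z(X))$. Sort all vertices by their new coordinates, breaking ties by $p'$.

The weight moved by clamping arrives with expected density $O(1/\log n)$ at every point $s$. To see this, fix one of the $O(\log n)$ possible values $R$. A region with $R(X)=R$ contributes density at most $w(Y(X))/(R\log^2n)$, and only if $p'(z(X))$ is within $2R$ of $s$. In that case at least half the expected weight of $Y(X)$ was within $3R$ of $s$ before clamping. So the weights $w(Y(X))$ of these regions sum to at most $12R$.

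Consider an edge $xy$ with an end in $Y(X)$. Both ends lie in $Y(X)\cup\mathrm{Hubs}(X)$, and clamping preserves the order of that set. The new interval between $x$ and $y$ either lies in the old one, or is a single point that almost surely carries no weight from outside $Y(X)$. So a loaded vertex ends up between $x$ and $y$ only if it began in the old interval, or was moved into the old interval by the clamping of another region. For an edge between hubs, the same holds with every region counted as another.

By independence, the expected length of $xy$ is at most
$$(1+o(1))\,\mathbf E|p'(x)-p'(y)|+\tfrac12\bigl(w(x)+w(y)\bigr).$$
The expected cost is thus at most $(1+o(1))(\Phi+\omega)$.

Finally, the intervals of radius $2R(X)$ around $p'(z(X))$ overlap for a parent and a child. Their union over a subtree is therefore a fixed interval, and its expected weight is at most twice its length. Each region accounts for $O(t)$ nodes of $\mathcal T$ and has $O(\log n)$ ancestors. By (3), the expected sum of spans is at most $(\Phi/a_0+D)\cdot\mathrm{polylog}$. Take $a=a_0/\mathrm{polylog}$ small enough. ∎

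**Lemma 8.2.** *There is a simple schedule of net cost at most $(1+o(1))(\Phi+\omega)+o(\mathrm{vol}(\Gamma))$.*

*Proof.* Start from the arrangement of Lemma 8.1. Working up the tree, enclose each $\mathrm{In}(A)$ tightly between two new weightless *markers*, joined by an edge of cost $a$. The markers are added to $\mathrm{In}(A')$ for every proper ancestor $A'$ of $A$. Their edge is counted in $E(A)$ as well. Lemma 8.1 bounds the resulting cost.

*Bounding the cuts.* Consider the depth-first order, in which each $\mathrm{In}(A)$ is contiguous and flanked by its markers, and each box is one block. An edge crossing a break is a marker edge or an edge at a hub, belonging to a node on one root-to-leaf path. By Lemma 7.1(4), all cuts of this order are at most some $T_0=\theta\cdot\mathrm{polylog}$.

Let $T=2^iT_0$ with $1\le i\le\Lambda$. Divide our arrangement at all breaks whose cut is at most $T$. Sort each stretch by the depth-first order, merging vertices of the same box into a block. An edge crossing a new break either crosses an end of the stretch or crosses a fixed break of the depth-first order. So all cuts are now at most $3T$. The markers still enclose their sets.

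A vertex in a stretch with more than one vertex previously paid more than $T/2$ per unit of weight. Summing a geometric series, the increases in gross cost for all $\Lambda$ choices of $i$ total at most $12$ times the old cost. We fix a choice that loses a factor of at most $1+12/\Lambda$.

*Adding dummies.* Add a negligible positive weight to every block. The *fences* of $A$ are its markers and the members of $\mathrm{Bag}(A)$. A *sector* of $A$ is an interval between consecutive fences that contains a block of $\mathrm{In}(A)$.

Working up the tree, let $w_A=w(\mathrm{In}(A))/L$. Insert an isolated *dummy* vertex of weight $w_A$ at each end of each sector of $A$. Add these dummies to $\mathrm{In}(A)$ and to the sets of its ancestors. The total weight grows by a factor of at most $1+2(k+1)/L$ per level of $\mathcal T$. For a large enough $L=\mathrm{polylog}$, the added weight times $3T$ is $o(\theta D)=o(\mathrm{vol}(\Gamma))$.

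*Segments.* Let $\beta_1,\dots,\beta_m$ be the blocks of $\mathrm{In}(A)$ in one sector. For $0\le i\le m$, let $x_i$ be the weight of the first $i$ of them. Let $c_i$ be the cost of the edges of $E(A)$ crossing a break of the sector that has exactly these $i$ blocks to its left. Then $a\le c_i\le3T$.

Let $g$ be the lower convex hull of the points $(x_i,c_i)$. The first and last blocks are dummies, so all slopes of $g$ have absolute value at most $3T/w_A$. Also $x_m\le2Lw_A$.

Put $\gamma=\log^{-0.6}n$, and divide the edges of $g$ into *arcs*. Those with absolute slope at most $\gamma^2a/(4Lw_A)$ form one arc. Two other consecutive edges share an arc if they agree in the sign of the slope and in $\lfloor\log_{1+\gamma}|\text{slope}|\rfloor$, and their three endpoints agree in $\lfloor\log_{1+\gamma}g\rfloor$. On each side of the minimum, values and slopes are monotone and vary within a polylogarithmic factor. So there are $O(\Lambda/\gamma)$ arcs.

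The chord of an arc exceeds $g$ by at most the width of the arc times the variation of its slope. For a single edge this is zero. For the nearly flat arc it is at most $\gamma^2a$. For any other arc it is at most $\gamma$ times the variation of $g$, hence at most $\gamma^2g$. Thus
$$\text{the chord has height at most }(1+\gamma^2)c_i\text{ at }x_i.\tag{4}$$
The blocks corresponding to one arc form a *segment* of $A$. Over all its sectors, $A$ has $O(k\Lambda/\gamma)\le q$ segments.

*Gathering.* Process the depths of $\mathcal T$ from the root down. For every segment of every node at the current depth, independently choose one of its blocks with probability proportional to weight. Move the whole segment, in order, to the place of that block.

Gathering for $A$ preserves the relative order of $\mathrm{In}(A)$ and the fences of $A$. So the points $(x_i,c_i)$ of a node are unchanged when its turn comes. After its turn it has at most $q$ runs. Each later segment lies wholly inside or wholly outside $\mathrm{In}(A)$, so later gathering creates no new runs of $A$.

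We claim that one depth multiplies the expected gross cost by at most $1+\gamma^2$. The sets $E(A)$ at one depth are disjoint, and no fence of a node at that depth moves. The expected weight arriving at the place of any block equals that block's weight. This settles the edges outside all the sets $E(A)$, whose ends stay put. The charges of $E(A)$ to $\mathrm{In}(A)$ and to its fences do not change.

It remains to consider the place of some other block, lying between $\beta_i$ and $\beta_{i+1}$ within a segment $\beta_{i'+1},\dots,\beta_{i''}$. The segment lands to its left with probability $(x_i-x_{i'})/(x_{i''}-x_{i'})$. The edges of $E(A)$ over this place then cost $c_{i''}$, and otherwise they cost $c_{i'}$. The expectation is the height of the chord at $x_i$. The weight arriving at the place is independent of the choices made for $A$, so (4) proves the claim.

Since $\gamma^2$ times the depth of $\mathcal T$ is $o(1)$, some outcome loses only a factor $1+o(1)$ overall. Delete the markers, the dummies, and the added weights. Merging consecutive blocks of the same box does not change the net cost, and leaves a simple schedule. ∎

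## 9 Dynamic programming and lifting

**Lemma 9.1.** *In polynomial time one can find a schedule whose net cost is at most $1+o(1)$ times that of the best simple schedule.*

*Proof.* Let $\eta=1/\log^2n$. To *round* a number is to raise it to the next power of $1+\eta$, leaving zero fixed. Our numbers have polylogarithmically many rounded values.

*Candidates for a box.* Fix everything in a simple schedule except the distribution of a box $P$ among its blocks. Call these blocks and the members of $\mathrm{Bag}(P)$ *items*. The portion $f(P)$ of the net cost that involves $P$ has two terms:

- Each vertex of $P$ pays its weight times the cost of the edges outside $E(P)$ that pass over its block.
- Each edge of $E(P)$ pays its cost times the weight outside $P$ between its ends.

So the objective is determined by the order of the items, a price for each block, and a distance between each two consecutive items. This is a labeling problem on a line. It is solved by one minimum cut, in a layered graph with a copy of $\Gamma[P]$ for each two consecutive blocks [Ish03]. We solve it for all orders and all rounded prices and distances. This gives $(\log n)^{O(q)}=n^{o(1)}$ *candidates* for $P$.

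Replacing the distribution of $P$ by the appropriate candidate keeps the schedule simple and adds at most $\eta f(P)$. The values $f(P)$ always sum to at most twice the net cost. When $i$ boxes remain to be replaced, choose the one with least $f(P)$. This loses a factor of at most $1+2\eta/i$. Using only candidates therefore loses a factor $1+O(\eta\log n)$.

*The dynamic program.* A *layout* of a node $A$ is an order of $\mathrm{Bag}(A)$ and the blocks of $\mathrm{In}(A)$, with the latter divided into at most $q$ groups of consecutive blocks. Its *value* is the net cost charged to blocks of $\mathrm{In}(A)$ for edges of $E(A)$. Its *signature* records:

- the order of the groups and the members of $\mathrm{Bag}(A)$;
- the weight of each group; and
- the cost of the edges of $E(A)$ crossing each break of that order.

The layouts of a leaf come from its candidates. For another node, take one layout of each child. Interleave their groups with the node's own hubs and its bag, in every way consistent with the children's orders, and regroup in every way. The new signature consists of sums of the children's numbers and of costs of the remaining edges of $E(A)$. The new value is the sum of the children's values plus, for each child's group, its weight times the cost of the other edges of $E(A)$ passing over it. Both can be computed from the children's signatures and values.

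At every node, round the signature, and keep one layout of least computed value for each rounded signature. There are $n^{o(1)}$ signatures and interleavings per node. Computed values never underestimate true values. They overestimate by a factor of at most $(1+\eta)^{O(\mathrm{depth}(\mathcal T))}=1+o(1)$. Any simple schedule made of candidates can be built by these operations, with its runs as groups. By induction, each table contains its rounded signature with no larger computed value. At the root, the value is the net cost. ∎

**Lemma 9.2.** *A schedule of net cost $M$ can be turned into an arrangement of $H$ of expected cost at most $(1+\varepsilon)M+O(\omega/\varepsilon)+o(\mathrm{vol}(\Gamma))$.*

*Proof.* List the blocks of a box $P$ in order. Call a prefix of the list *cheap* if the edges from it to the rest of $P$ cost at most $c(\partial P)/\varepsilon$. The empty prefix and the whole list are cheap. Merge the blocks between consecutive cheap prefixes. Put each merged block at the place of one of its constituents, chosen independently with probability proportional to weight, or arbitrarily if all weigh zero.

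Consider the place of a block of another box. If the prefix of $P$ to its left was cheap, the edges of $E(P)$ over it are unchanged. Otherwise they used to cost more than $c(\partial P)/\varepsilon$, and now they cost at most $c(\partial P)/\varepsilon+c(\partial P)$. The expected weight arriving at this place is unchanged, and is independent of the choices for $P$. So the expected net cost is at most $(1+\varepsilon)M$.

Order each block by the inner arrangement of its box. It remains to charge each $v\in P$ for the edges of $E(P)$. Edges with both ends in $v$'s block charge no more than in the inner arrangement. The others cost at most $2c(\partial P)/\varepsilon+c(\partial P)$ at each break adjacent to $v$. Now apply Lemma 7.1(2). ∎

We can now assemble the four steps.

*Proof of Theorem 2.1.* Consider each length function $\ell$ from Lemma 7.3. Apply Lemmas 9.1 and 9.2 to each host, and delete all vertices of weight zero. Every edge between two parts of the piece is represented in the host by a path of the same cost. By the triangle inequality, we obtain an arrangement of the parts of no greater cost.

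Starting from the last piece, recursively replace each part by the arrangement of the piece from which it was formed. This lengthens an edge between parts $x$ and $y$ by at most $(w(x)+w(y))/2$, for a total of at most $\sum_\Gamma\omega(\Gamma)/2$.

By Lemmas 8.2, 9.1, and 9.2, the resulting arrangement of $G$ has expected cost at most
$$\sum_\Gamma\Bigl[(1+2\varepsilon)\Phi(\Gamma)+O(\omega(\Gamma)/\varepsilon)+o(\mathrm{vol}(\Gamma))\Bigr].$$
For the good $\ell$ of Lemma 7.3, Lemma 4.1 bounds this by
$$(1+O(\varepsilon))\mathrm{OPT}+O(n\,c(E)/\varepsilon)+\bigl(O(\delta/\varepsilon)+o(1)\bigr)\mathrm{vol}(\ell).$$
Since $\delta=\varepsilon^3$ and $\mathrm{vol}(\ell)=O(\mathrm{OPT}/\varepsilon)$, the last term is $O(\varepsilon)\mathrm{OPT}$. Divide by $n$ to return to unit weights, and rescale $\varepsilon$. For $n\ge n_0(h,\varepsilon)$, every step takes polynomial time with an exponent independent of $\varepsilon$. ∎

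Theorems 1.1 and 1.2 follow by Lemma 3.1.

**Final remarks.** The threshold $n_0$ is enormous, because the error in Lemma 5.3 decays only like $1/\log\log\log n$. Is there a scheme with a reasonable dependence on $\varepsilon$? Is there a deterministic one? Our analysis controls the sum of the cuts of an arrangement. Can the largest cut be approximated equally well, giving a scheme for planar cutwidth?
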